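\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\bb}[1]{[\![#1]\!]}
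\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title[The Higgs mechanism in three dimensions]{Continuum limits and mass gap for Yang-Mills-Higgs theories in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that three-dimensional lattice Yang-Mills-Higgs theories with completely broken gauge symmetry, such as the $U(1)$ and $SU(2)$ Higgs models, have a mass gap at weak coupling which is uniform in the lattice spacing. Along subsequences, we obtain non-Gaussian, reflection positive continuum limits on $\R^3$ with a unique vacuum and a mass gap. The proof uses no cluster expansion. Reflection positivity reduces both the large-field problem and the mass gap to small-field integrals on eight tori. These integrals are evaluated in the Landau gauge, using a truncated flow equation and Girsanov's theorem.
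\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The probabilistic construction of gauge theories coupled to scalar matter has advanced quickly in recent years. Its subject is the formal Yang-Mills-Higgs measure
\begin{equation}\label{eq:formal}
Z^{-1}\exp\Big(-\frac1\hbar\int \Big(\frac12|F_A|^2+\frac12|D_A\phi|^2+\cU(\phi)\Big)dx\Big)\,dA\,d\phi .
\end{equation}
The principal physical prediction about \eqref{eq:formal} is the Higgs mechanism: if the minima of $\cU$ break the gauge symmetry completely, then the theory has a mass gap. The rigorous results which are closest to this prediction fall into three groups.
\begin{enumerate}[label=(\roman*)]
\item \emph{Constructions in the continuum.} In two dimensions, the Abelian model was constructed by Brydges, Fr\"ohlich, and Seiler \cite{BFS81}. Bringmann and Cao \cite{BC24} proved that its Langevin dynamics on the torus is globally well-posed. Very recently, Bringmann, Cao, Hairer, and Zhao \cite{BCHZ26} constructed the non-Abelian measure on the two-dimensional torus. In three dimensions, Ba\l aban proved ultraviolet stability for the Abelian-Higgs model \cite{Bal82} and for pure Yang-Mills theory \cite{Bal85}. King \cite{Kin86} constructed the Abelian-Higgs model and verified the Osterwalder-Schrader axioms other than clustering. Local solutions of the non-Abelian Langevin dynamics were obtained in \cite{CCHS24}.
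\item \emph{Mass gaps on the lattice.} Exponential decay of correlations is known for several lattice Higgs models \cite{OS78,BBIJ84,CY25}, in regimes which do not lead to an interacting continuum limit.
\item \emph{Gaussian scaling limits.} Chatterjee \cite{Cha24} showed that the $SU(2)$ Higgs model converges to a massive Gaussian field if the coupling tends to zero quickly enough with the lattice spacing. This was extended to other groups in \cite{RYZ26}. The existence of a non-Gaussian scaling limit is posed as an open problem in \cite{Cha24}.
\end{enumerate}

To establish the Higgs mechanism in an interacting quantum field theory, one needs a gap which survives the removal of both cutoffs at fixed coupling. For the Abelian model, Ba\l aban, Imbrie, and Jaffe \cite{BIJ85,BIJ88} began a program with this aim, which to our knowledge was not completed. For non-Abelian groups in three dimensions, we are not aware of a construction of \eqref{eq:formal} even in finite volume. Our main result treats both cases. Its precise form is Theorem \ref{thm:main} below.

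\begin{theorem}[Informal version]
At weak coupling, three-dimensional Yang-Mills-Higgs theory with complete symmetry breaking has a mass gap in infinite volume, uniformly in the lattice spacing. It has subsequential continuum limits, and each of them is non-Gaussian and massive.
\end{theorem}

\subsection{Setting}

Let $\V$ be a finite-dimensional Euclidean space and let $G\subseteq O(\V)$ be a non-trivial, compact, connected Lie group with Lie algebra $\g$. We equip $\mathrm{End}(\V)$ with any fixed multiple of the Hilbert-Schmidt norm. The potential is $\cU=\cU_4+P_0$. Here $\cU_4$ is a $G$-invariant quartic form which is positive away from the origin, and $P_0$ is a $G$-invariant quadratic form.

\begin{hypothesis}[Complete symmetry breaking]\label{hyp}
The minimizers of $\cU$ form a single orbit $Gv$, the stabilizer of $v$ is trivial, and the kernel of the Hessian $\cU''(v)$ equals $\g v$.
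\end{hypothesis}

The hypothesis holds for $U(1)$ acting on $\mathbb{C}$ and for $SU(2)$ acting on $\mathbb{C}^2$, with $\cU$ any positive multiple of $|\phi|^4-2|\phi|^2$. It also holds for $SU(N)$ and $SO(N)$ acting on complex and real $N\times(N-1)$ matrices, respectively, with $\cU=\Tr((\phi^*\phi)^2-2\phi^*\phi)$.

The \emph{vector masses} are the square roots of the eigenvalues of the form $a\mapsto|av|^2$ on $\g$. The \emph{scalar masses} are the square roots of the non-zero eigenvalues of $\cU''(v)$. We write $m_{\cl}>0$ for the smallest of all these masses.

All lattice spacings $\ep$ and all side lengths of tori are powers of two. A configuration on the lattice of spacing $\ep$ in a rectangular three-dimensional torus $\T$ consists of link variables $U_{xy}=U_{yx}^{-1}\in G$ and site variables $\phi_x\in\V$. Gauge transformations act by $U^g_{xy}=g_xU_{xy}g_y^{-1}$ and $\phi^g_x=g_x\phi_x$. For a $G$-invariant quadratic form $P$, the Wilson action is
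\begin{equation}\label{eq:action}
S_P(U,\phi):=\ep^3\bigg(\sum_{\square}\frac{|U_\square-1|^2}{2\ep^4}+\sum_{\{x,y\}}\frac{|U_{xy}\phi_y-\phi_x|^2}{2\ep^2}+\sum_x(\cU_4+P)(\phi_x)\bigg),
\end{equation}
where $U_\square$ is the holonomy around a plaquette. We study the probability measure
\begin{equation}\label{eq:measure}
d\bP_\T:=Z_\T^{-1}\exp\big(-\hbar^{-1}S_{P+\hbar\ep^{-1}k_1+\hbar^2k_2(\ep)}\big)\,dU\,d\phi ,
\end{equation}
where $dU$ is the product of Haar measures. The mass counterterms $k_1$ and $k_2(\ep)=O(\log\ep^{-1})$ are $G$-invariant quadratic forms on $\V$. They are given by one-loop and two-loop diagrams, do not depend on $P$, $\hbar$, or $\T$, and are defined in Section \ref{sec:flow}.

Let $P=P_0$ and suppose that the infinite-volume limit of \eqref{eq:measure} exists. We then let $\cO_\ep\colon\R^3\to\R$ be the random function whose value on each lattice cell is the average of $|\phi_x|^2-\E|\phi_x|^2$ over the eight corners of the cell. This is the basic gauge invariant local field.

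\subsection{Main result}

\begin{theorem}[Higgs mechanism in three dimensions]\label{thm:main}
Assume Hypothesis \ref{hyp}, let $P=P_0$, and let $0<m<m_{\cl}$. There exists $\hbar_0>0$ such that the following holds for all $0<\hbar\le\hbar_0$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:gap} (Uniform mass gap) For every $\ep\le\hbar$, the measures \eqref{eq:measure} on $(\R/2^n\Z)^3$ converge locally in total variation as $n\to\infty$. Under the limit,
\[
|\Cov(F,F')|\le e^{-mr}\|F\|_{L^2}\|F'\|_{L^2}
\]
whenever $r\in\ep\mathbb{N}$, $F$ depends only on the variables in $\{x_1\le0\}$, and $F'$ depends only on those in $\{x_1\ge r\}$.
\item\label{it:limit} (Continuum limits) For fixed $\hbar$, the laws of $(\cO_\ep)_{\ep\le\hbar}$ are tight in $\mathcal{S}'(\R^3)$. Every limit point $\cO$ as $\ep\to0$ has moments of all orders, is invariant under translations and the symmetries of the cube, and is reflection positive. The Osterwalder-Schrader Hamiltonian $H$ has $0$ as a simple eigenvalue and has no spectrum in $(0,m)$.
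\item\label{it:nontrivial} (Non-triviality) No limit point is Gaussian, and $H\ne0$.
\end{enumerate}
Furthermore, let $f\in C_c^\infty(\R^3)$ have mean zero. As $\hbar\to0$, and for any choice of limit points, $\hbar^{-1/2}\cO(f)$ converges in law to a centered Gaussian with variance
\begin{equation}\label{eq:variance}
\Sigma(f):=4\big\langle fv,(-\Delta+\cU''(v))^{-1}fv\big\rangle .
\end{equation}
\end{theorem}

\begin{remark} We comment on the scope of Theorem \ref{thm:main}.
\begin{enumerate}[label=(\alph*)]
\item (Weak coupling) The parameter $\hbar$ stays fixed as $\ep\to0$. By the scaling relation \eqref{eq:scaling}, small $\hbar$ is equivalent to arbitrary gauge and quartic couplings together with a large, symmetry breaking mass term.
\item (Observables) Part \ref{it:gap} applies to all observables, including Wilson loops and lines. It is therefore inherited by the limit of any renormalized local observables. We construct only the limit of $|\phi|^2$.
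\item (What is not proved) We prove neither the uniqueness of the continuum limit nor its invariance under all rotations.
\end{enumerate}
\end{remark}

\subsection{Overview of the argument}

Let $\delta(\ell)$ be the distance of $\log Z_\T$ from a multiple of the volume, as $\T$ ranges over the eight tori with sides in $\{\ell,2\ell\}$. The argument is organized around this number.

\subsubsection{The infrared problem} Once $\delta(\ell)$ is small, transfer matrices in the three coordinate directions give $\delta(2\ell)\lesssim\delta(\ell)^2$, and this implies a mass gap. This doubling mechanism comes from the proof of the Haldane gap in \cite{OAI26}, and was extended to higher dimensions by Grover \cite{Gro26}. We prove the version we need in Section \ref{sec:RP}. The divergent vacuum energy drops out of $\delta(\ell)$. It therefore suffices to show that, on a \emph{fixed} large torus and uniformly in $\ep$, the non-extensive part of $\log Z_\T$ converges to that of massive free fields as $\hbar\to0$.

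\subsubsection{Large fields} We call a cube regular if, in some gauge, the rescaled connection is small and the rescaled Higgs field is bounded in a norm of regularity $-2/3$. If a cube is regular with high probability on a torus of comparable size, then the chessboard estimate \cite{FILS78} shows the same on every larger torus, with a loss of a constant factor in the exponent. In the other direction, if all small cubes in a torus are regular, then their gauges can be glued, as in \cite{Uhl82}, into a global Landau gauge around a flat connection. The resulting small-field integral restores the original exponent. The induction closes because the dimensionless coupling $\hbar\ell$ is smaller on smaller scales. The combination of chessboard estimates with bounds on the vacuum energy goes back to \cite{GJS75}.

Gauge transformations cannot in general be applied at regularity $-2/3$. We circumvent this by also controlling the divergence of the connection. The null-form estimate used in \cite{BC24} for the Coulomb gauge then shows that all transition functions are Lipschitz.

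\subsubsection{Small fields} We solve Polchinski's equation \cite{Pol84} up to a high but finite order, using the inductive scheme of \cite{KKS92}; see also \cite{Duc21}. The truncated solution defines a drift, and Girsanov's theorem integrates out the short scales with a deterministic error bound. Related uses of a drift appear in \cite{BG21,GM24}, and multi-scale small-field conditions in \cite{BCG80}. The Faddeev-Popov determinant is controlled through the shift symmetry of the ghosts in the Landau gauge \cite{Tay71}. Our scale decomposition breaks gauge invariance and could therefore generate a divergent mass for the connection. We exclude this by computing the same integral around two different flat connections.

\subsection{Further discussion and future directions}

The natural next step is to prove uniqueness and rotation invariance of the limit. This should require a version of Section \ref{sec:small} around backgrounds which are not flat. Hypothesis \ref{hyp} is not used in the ultraviolet bounds (Propositions \ref{prop:laplace} and \ref{prop:large}). It enters only through the one-loop computation. If a non-Abelian subgroup remains unbroken, then a gap cannot be seen semiclassically, and a different reason for the smallness of $\delta(\ell)$ is needed.

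\section{Preliminaries}

\subsection{Parameters and notation}

We fix $\alpha:=1/3$, $\beta:=2/3$, and $n_0:=2000$. Implicit constants never depend on $\ep$ or $\hbar$. A \emph{unit torus} is a torus with sides in $\{1,2\}$.

Inner products and $L^p$-norms are taken with respect to $\ep^3\sum_x$. We write $\nabla$ and $d$ for the lattice gradient and exterior derivative, $\dv=-d^*$ for the divergence of one-forms, and $\lambda=-\Delta$ for the lattice Laplacian. We write $U_{xy}=e^{\ep A_{xy}}$ with $A_{yx}=-A_{xy}$, and $X=(A,\phi)$. In the product of a function and a one-form, the function is evaluated at the starting point of each positively oriented link.

A \emph{twist} is a homomorphism $\rho$ from the period lattice of $\T$ to $G$. Its centralizer is $G_\rho$. A field on $\ep\Z^3$ is \emph{$\rho$-periodic} if translation by a period $n$ acts on it as the constant gauge transformation $\rho(n)$. Any lattice gauge transformation with $h_{x+n}=\rho(n)h_x$ identifies configurations on $\T$ with $\rho$-periodic ones, preserving the action and the measure. On $\rho$-periodic fields, $\lambda$ is diagonalized by plane waves with shifted momenta. Its kernel consists of constants, and its non-zero spectrum is bounded below by some $c_\rho>0$. The symbol $\ext$ stands for any number $c|\T|$ in which $c$ may depend on $(\ep,\hbar,P)$, but not on $\T$ or $\rho$.

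Under the substitution $x=\ell x'$, $\phi=\phi'/\ell$, the model \eqref{eq:measure} on $\ell\T$ becomes the model on $\T$ with parameters
\begin{equation}\label{eq:scaling}
\ep/\ell,\qquad \hbar\ell,\qquad P_\ell:=\ell^2P+(\hbar\ell)^2\big(k_2(\ep)-k_2(\ep/\ell)\big),
\end{equation}
and $\log Z$ changes by $\ext$. We will see that $|k_2(\ep)-k_2(\ep/\ell)|\lesssim|\log\ell|$.

\subsection{Scale decomposition}

For $s\ge\ep$, we let $|f|_s:=\sum_{j=0}^2s^j\|\nabla^jf\|_{L^\infty}$. The following construction is a variant of \cite{Bau13}.

\begin{lemma}[Finite-range decomposition]\label{lem:frd}
There are polynomials $(p_s)_{s\ge\ep}$ in $\lambda$, piecewise linear and non-increasing in $s$, with $p_\ep=1$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item The operator $p_s$ has range $O(s)$. Furthermore, $0\le p_s\lesssim(1+s^2\lambda)^{-10}$ and $1-p_s\lesssim(s^2\lambda)^2$.
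\item Let $\dot C_s:=-d^*d\,\lambda^{-2}\partial_sp_s$, acting on functions or one-forms. Its kernel is a bounded number of terms $s^{-5}\ep^3\sum_z\sigma_{s,z}\otimes\sigma'_{s,z}$. Each $\sigma_{s,z}$ and $\sigma'_{s,z}$ has the form $d^*\psi$, where $\psi$ is supported within distance $O(s)$ of $z$ and $|d^*\psi|_s+s^{-1}\|\psi\|_{L^\infty}\lesssim1$.
\end{enumerate}
\end{lemma}

On functions and divergence-free one-forms, we have $\dot C_s=-\lambda^{-1}\partial_sp_s$. The test functions $\sigma,\sigma'$ have mean zero, and they are divergence-free if they are one-forms.

\begin{proof}
Write $\ep^2\lambda=12\sin^2\theta$ and $r_j:=(\sin(2^j\theta)/(2^j\sin\theta))^{10}$. This is a polynomial in $\lambda$ of degree $O(2^j)$. For $s=2^j\ep$, set $p_s:=1-(1-r_j^2)^2$, and interpolate linearly. Since $r_j\lesssim(1+s^2\lambda)^{-5}$ and $1-r_j^2\lesssim s^2\lambda$, we obtain (i). Moreover,
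\[
\lambda^{-2}(p_s-p_{2s})=r_jr_j',\qquad r_j':=r_j\,\frac{1-\cos^{20}(2^j\theta)}{\lambda}\,\frac{2-r_j^2-r_{j+1}^2}{\lambda},
\]
and $r_j'$ is a polynomial with $0\le r_j'\lesssim s^4r_j$. Up to bounded factors, we take $\sigma_{s,z}=s^4d^*r_j\delta_z$ and $\sigma'_{s,z}=d^*r_j'\delta_z$. The bounds follow by Fourier inversion.
\end{proof}

\subsection{Function spaces}

For an open set $O\subseteq\R^3$, we define
\[
\|u\|_O:=\sup k^{\beta-3}|\langle u,\psi\rangle| .
\]
The supremum is over $k\in[\ep,1]$ and all $\psi$ with $|\psi|_k\le1$ which are supported in a ball of radius $k$ inside $O$. This is a lattice version of the H\"older norm of regularity $-\beta$. For connections $A$ and for matrix-valued functions $g$, we also set
\[
\bb{A}_O:=\|A\|_O+\|\dv A\|_O,\qquad \bb{g}_O:=\|g\|_{L^\infty(O)}+\|\nabla g\|_{L^\infty(O)}+\|\Delta g\|_O .
\]
We omit the subscript if $O=\R^3$. Finally, we let $\tn{u}_s:=\|u\|+s^\beta|u|_s$. Then $\tn{p_su}_s\lesssim\|u\|$.

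\begin{lemma}[Basic estimates]\label{lem:basic}
Let $B$ be a ball of radius $k\in[\ep,1]$. With all norms on the right-hand sides taken on a concentric ball of radius $O(k)$, it holds that
\begin{align}
\|u\|_{L^\infty(B)}&\lesssim\ep^{-\beta}\|u\|,\qquad \|\dv A\|_B\lesssim\ep^{-\alpha}\|A\|_{L^\infty},\label{eq:bernstein}\\
\|gu\|_B&\lesssim(\|g\|_{L^\infty}+k\|\nabla g\|_{L^\infty})\|u\|,\label{eq:product}\\
\|\dv(gA)\|_B&\lesssim\|g\|_{L^\infty}\|\dv A\|+\|\nabla g\|_{L^\infty}\|A\|,\label{eq:null}\\
\|\nabla g\|_{L^\infty(B)}&\lesssim k^{-\beta}\|\nabla g\|+k^\alpha\|\Delta g\|.\label{eq:schauder}
\end{align}
For $\rho$-periodic fields on a unit torus, we have $\bb{g}\lesssim_\rho\|\Delta g\|$ if $g\perp\ker\Delta$, and
\begin{equation}\label{eq:GN}
\|u\|_{L^4}^2\lesssim k^\alpha\|u\|\,\|\nabla u\|_{L^2}+k^{-2\beta}\|u\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The estimates \eqref{eq:bernstein} follow from the definition. We may assume that $k$ is dyadic, and we use $1=p_k+\sum_{s<k}(p_s-p_{2s})$, where $s$ is dyadic.

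Suppose that $\psi$ is supported in $B$ and satisfies only $|\psi|+k|\nabla\psi|\le1$. Then $|(p_s-p_{2s})\psi|_s\lesssim s/k$. A partition of unity on scale $s$ gives
\[
|\langle u,\psi\rangle|\lesssim\sum_{s\le k}k^3s^{-\beta}(s/k)\|u\|\lesssim k^{3-\beta}\|u\| .
\]
Thus, Lipschitz test functions are allowed, which proves \eqref{eq:product}. For \eqref{eq:null}, let $g_0$ be the value of $g$ at a point in the support of a test function $\psi$. Then $\langle\dv((g-g_0)A),\psi\rangle=-\langle A,(g-g_0)^*\nabla\psi\rangle$, and $(g-g_0)^*\nabla\psi$ is $O(\|\nabla g\|_{L^\infty})$ times a Lipschitz test function.

Since $p_s-p_{2s}$ is divisible by $\lambda$, we have $|(p_s-p_{2s})\nabla g|\lesssim s^\alpha\|\Delta g\|$. This gives \eqref{eq:schauder}. The periodic estimate follows in the same way, since $p_1\lambda^{-1}$ has a smooth kernel on $(\ker\Delta)^\perp$. Finally, the $L^2$ and $L^\infty$-norms of $(p_s-p_{2s})u$ are $O(s\|\nabla u\|_{L^2})$ and $O(s^{-\beta}\|u\|)$. H\"older's inequality and summation give \eqref{eq:GN}.
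\end{proof}

Since $\beta>1/2$, Sobolev's inequality gives $\|u\|\lesssim\|u\|_{L^5}\lesssim\|u\|_{H^1}$. In particular, \eqref{eq:GN} implies $\|u\|_{L^4}^2\lesssim\|u\|\,\|u\|_{H^1}$.

\section{Reflection positivity}\label{sec:RP}

In this section, we control arbitrarily large tori in terms of
\[
\delta(\ell):=\inf_{e\in\R}\ \max\big\{\big|\log Z_\T-e|\T|\big|\colon \T\text{ has sides in }\{\ell,2\ell\}\big\},\qquad \ell\ge4\ep .
\]
The measure \eqref{eq:measure} is Markov and symmetric with respect to coordinate planes through lattice sites, and is therefore reflection positive \cite{OS78}. If $n$ is any side length of $\T$, then $Z_\T=\Tr\mathsf{T}^{n/\ep}$. Here the transfer matrix $\mathsf{T}$ depends only on the cross-section. It is a self-adjoint Hilbert-Schmidt operator with a strictly positive kernel, so $\|\mathsf{T}\|$ is a simple eigenvalue. Only even powers of $\mathsf T$ occur in our traces.

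\begin{lemma}[Extension to larger tori]\label{lem:extension}
Suppose that $|\log Z_\T-e|\T||\le\delta$ for all tori with sides in $\{\ell,2\ell\}$. Then every torus $\T$ with sides at least $\ell$ satisfies
\begin{equation}\label{eq:extension}
\big|\log Z_\T-e|\T|\big|\le8\delta\,|\T|/\ell^3 .
\end{equation}
If the event $\mathcal{A}$ depends only on a closed lattice cube of side $\ell/2$, then
\begin{equation}\label{eq:chess}
\bP_\T(\mathcal{A})\le\big(e^{9\delta}\,\bP_{(\R/\ell\Z)^3}(\mathcal{A})\big)^{1/8}.
\end{equation}
\end{lemma}

\begin{proof}
Fix the cross-section and let $h(j)$ be the value of $\log Z_\T-e|\T|$ for side length $j\ell$. By the spectral theorem, $h$ is convex and $h(j)/j$ is non-increasing. Hence
\[
h(1)+(j-1)(h(2)-h(1))\le h(j)\le jh(1).
\]
We obtain \eqref{eq:extension} by using this in each direction.

Let $N:=|\T|/\ell^3$. Let $\mathcal{A}^*$ be the intersection of the $8N$ reflected copies of $\mathcal{A}$, and write $Z_\T(\mathcal{A}^*):=Z_\T\bP_\T(\mathcal{A}^*)$. The chessboard estimate \cite{FILS78} states that $\bP_\T(\mathcal{A})\le\bP_\T(\mathcal{A}^*)^{1/8N}$. In each direction, $Z_\T(\mathcal{A}^*)$ has the form $\Tr(KK^*)^j$, which is at most $(\Tr KK^*)^j$. Thus $Z_\T(\mathcal{A}^*)\le Z_{(\R/\ell\Z)^3}(\mathcal{A})^N$. Together with \eqref{eq:extension}, this gives \eqref{eq:chess}.
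\end{proof}

\begin{proposition}[Doubling, cf.\ \cite{OAI26,Gro26}]\label{prop:doubling}
There is an absolute constant $C_0$ with the following property. If $C_0\delta(\ell)\le e^{-m\ell}\le1/2$, then the conclusions of Theorem \ref{thm:main}.\ref{it:gap} hold. On any cube of side $\ell$, the infinite-volume measure and $\bP_{(\R/2\ell\Z)^3}$ have total variation distance $O(\delta(\ell))$.
\end{proposition}

\begin{proof}
Fix a direction and a cross-section with sides in $\{2\ell,4\ell\}$. Normalize $\mathsf{T}$ so that $\|\mathsf{T}\|=1$, and let $x(n):=\Tr\mathsf{T}^{n/\ep}-1$. Then $0\le x(2n)\le\min(x(n),x(n)^2)$. Writing $Z(n)$ for the partition function with side length $n$, we get
\begin{equation}\label{eq:purity}
\log(1+x(n))\le2\log Z(n)-\log Z(2n)\le2x(n).
\end{equation}
By \eqref{eq:extension}, the middle term is $O(\delta(\ell))$ for $n=\ell$. Hence $x(\ell)\lesssim\delta(\ell)$ and $x(2\ell)\lesssim\delta(\ell)^2$. Every torus with sides in $\{2\ell,4\ell\}$ is obtained from $(\R/2\ell\Z)^3$ by at most three doublings. Using \eqref{eq:purity} with $n=2\ell$, we obtain $\delta(2\ell)\le C_0\delta(\ell)^2$. By iteration, $C_0\delta(L)\le(C_0\delta(\ell))^{L/\ell}\le e^{-mL}$ for all dyadic $L\ge\ell$.

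Let $|F|\le1$ depend on a cube of side $L$, and let $\T$ have sides in $\{2L,4L\}$. Then $\E_\T F=\Tr(\widehat F\,\mathsf{T}^{(n-L)/\ep})/\Tr\mathsf{T}^{n/\ep}$. The kernel of $\widehat F$ is dominated by that of $\mathsf{T}^{L/\ep}$, so $\|\widehat F\|\le1$. Therefore $\E_\T F$ differs from the expectation on the infinite cylinder by $O(x(L))=O(\delta(L))$. In particular, doubling one side changes it by $O(\delta(L))$. Summation over $L$ gives the convergence and the total variation bound.

On the cylinder with cross-section $(\R/2L\Z)^2$, the configurations on consecutive slices form a reversible Markov chain. On mean-zero functions, its transition operator has norm at most $x(L)^{\ep/L}\le(Ce^{-mL})^{\ep/L}$. Letting $L\to\infty$ proves the covariance bound for bounded local functions, and the general case follows by density.
\end{proof}

\section{Gauge fixing}\label{sec:gauge}

From now on, $\T$ is a unit torus unless stated otherwise, and $\ep$ is small. We first show that locally regular configurations lie in finitely many Landau gauge charts. We then compute the measure in each chart.

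\subsection{Lipschitz gauge transformations}

\begin{lemma}[Action of gauge transformations]\label{lem:action}
On bounded sets, and uniformly in small $\ep$, the map $(A,\phi)\mapsto(A^g,\phi^g)$ is bounded and Lipschitz in the norm $\bb{A}+\|\phi\|$, provided that $\bb{g}$ is bounded. The map $(A,\omega)\mapsto A^{\exp\omega}$ is bounded and analytic on an $\ep$-independent complex ball in $\bb{A}+\bb{\omega}$. Both statements also hold locally, after shrinking the domain.
\end{lemma}

\begin{proof}
Let $L_{xy}:=\ep^{-1}\log(g_xg_y^{-1})$. The Baker-Campbell-Hausdorff formula gives
\[
A^g=\Ad(g)A+L+R,\qquad |R|\lesssim\ep|A||\nabla g| .
\]
The first term is controlled by \eqref{eq:product} and \eqref{eq:null}. For the second, Taylor expansion gives $\dv L=-(\Delta g)g^{-1}+O(|\nabla g|^2)$. For the third, both parts of \eqref{eq:bernstein} and $\alpha+\beta=1$ give $\bb{R}\lesssim\|A\|\,\|\nabla g\|_{L^\infty}$. For any smooth map $\Psi$, we have $\Delta\Psi(\omega)=\Psi'(\omega)\Delta\omega+O(|\nabla\omega|^2)$, so composition with $\Psi$ preserves bounded sets in $\bb{\cdot}$. All these bounds hold for complexified fields. The Lipschitz bound follows from Cauchy's estimates.
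\end{proof}

\begin{lemma}[Regularity of transition functions]\label{lem:transition}
Let $e^{\ep A'}=(e^{\ep A})^g$, where $g$ is an arbitrary lattice gauge transformation.
\begin{enumerate}[label=(\roman*)]
\item If $O$ is a box and $\bb{A}_O,\bb{A'}_O\le\eta\ll1$, then $\|\nabla g\|_{L^\infty(O')}+\|\Delta g\|_{O'}\lesssim_{O'}\eta$ for each $O'\Subset O$.
\item If $A,A',g$ are $\rho$-periodic, $\dv A=\dv A'=0$, and $\|A\|,\|A'\|\le\eta\ll_\rho1$, then $g$ is a constant in $G_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{L}$ be the operator-valued one-form $\mathcal{L}h:=hA-A'h$. Then $g_y=e^{\ep\mathcal{L}_{xy}}g_x$, and hence
\[
\nabla g=\mathcal{L}g+R,\qquad |R|\lesssim\ep|\mathcal{L}||\nabla g|\lesssim\eta\ep^\alpha|\nabla g| .
\]
On a ball of radius $k$, the estimates \eqref{eq:bernstein}--\eqref{eq:null} yield
\begin{equation}\label{eq:transition}
\|\nabla g\|\lesssim\eta(1+k\|\nabla g\|_{L^\infty}),\qquad \|\Delta g\|\lesssim\|\dv\mathcal{L}\|+\eta\|\nabla g\|_{L^\infty}.
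\end{equation}
In case (ii), we obtain $\|\nabla g\|_{L^\infty}\lesssim_\rho\eta\|\nabla g\|_{L^\infty}$, so $\nabla g=0$.

In case (i), let $D(x):=\dist(x,O^c)$ and let $N$ be the maximum of $D(x)|\nabla g(x)|$ over $D(x)\ge3\ep$. If $D(x)\lesssim\ep$, then $D(x)|\nabla g(x)|\lesssim\eta$ by \eqref{eq:bernstein}. Otherwise, we use \eqref{eq:schauder} and \eqref{eq:transition} with $k$ a small multiple of $D(x)$. This gives $N\lesssim\eta(1+N)$, and hence $N\lesssim\eta$. The bound on $\Delta g$ follows from \eqref{eq:transition}.
\end{proof}

\begin{lemma}[Landau gauge]\label{lem:landau}
If $A$ is $\rho$-periodic and $\bb{A}\ll_\rho1$, then there is a $\rho$-periodic $\omega$ such that $\dv A^{\exp\omega}=0$ and $\bb{\omega}\lesssim_\rho\|\dv A\|$.
\end{lemma}

\begin{proof}
Write $A^{\exp\omega}=A-\nabla\omega+N(A,\omega)$. Then $N(A,0)=0$, and by Lemma \ref{lem:action} the derivative of $N$ in $\omega$ is $O(\bb{A}+\bb{\omega})$. Divergences are orthogonal to $\ker\Delta$. Thus $\omega\mapsto\Delta^{-1}\dv(A+N(A,\omega))$ is a contraction on a small ball.
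\end{proof}

\subsection{Gluing}

We fix a bounded set $\mathcal{P}$ of $G$-invariant quadratic forms. We choose $K$ so that, for $P\in\mathcal{P}$, each minimizer $w$ of $\cU_4+P$ satisfies $\|w\|\le K-1$ as a constant field. We let $K_1$ be a large multiple of $K$.

\begin{definition}[Charts]
Let $\cH_\rho$ be the space of $\rho$-periodic $X=(A,\phi)$ with $\dv A=0$. The \emph{chart} at $\rho$ is
\[
\fB_\rho:=\{X\in\cH_\rho\colon\|A\|\le r_\rho,\ \|\phi\|\le K_1\},
\]
where $r_\rho>0$ is small and independent of $\ep$. For $E\subseteq\fB_\rho$, we let $[E]$ be the set of configurations on $\T$ which are gauge equivalent to an element of $E$. The trivial twist is denoted by $1$.
\end{definition}

\begin{definition}[Regular cubes]
A configuration is \emph{regular} on an open cube $Q$ of side $1/2$ if its restriction to $\overline Q$ is gauge equivalent to some $(e^{\ep A},\phi)$ with $\bb{A}_Q\le\eta$ and $\|\phi\|_Q\le K$. Regularity on a cube of side $\ell/2$ is defined through the rescaling in \eqref{eq:scaling}.
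\end{definition}

The constant $\eta$ is fixed by the next proposition.

\begin{proposition}[Gluing]\label{prop:gluing}
There are $\eta>0$ and, for each unit torus, finitely many twists, including the trivial one, with the following property. If a configuration is regular on all cubes of side $1/64$ with corners in $2^{-9}\Z^3$, then it belongs to $\cC:=\bigcup_\rho[\fB_\rho]$.
\end{proposition}

\begin{proof}
Let $Q_i$ be these cubes, let $O_i$ be the concentric cubes of half the side length, and let $g_i$ be a regular gauge on $Q_i$. By Lemma \ref{lem:transition}, there are constants $h'_{ij}\in G$ such that $g_{ij}:=g_ig_j^{-1}$ satisfies $\bb{g_{ij}-h'_{ij}}\lesssim\eta$ near $O_i\cap O_j$. On non-empty triple overlaps, $h'_{ij}h'_{jk}=h'_{ik}+O(\eta)$. Since $G$ is compact, the distance from $(h'_{ij})$ to the compact set of exact constant cocycles tends to zero with $\eta$.

Suppose that the $g_{ij}$ are close to an exact constant cocycle $(h_{ij})$. Let $(\chi_j)$ be a smooth partition of unity subordinate to $(O_j)$, and let $\Pi$ be the nearest-point projection onto $G$. On $O_i$, we define
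\[
u_i:=\Pi\Big(\sum\nolimits_j\chi_j\,g_{ij}h_{ji}\Big).
\]
Then $\bb{u_i-1}$ is small. Since $\Pi$ commutes with left and right multiplication by $G$, we have $u_i=g_{ik}u_kh_{ki}$. Hence the gauges $u_i^{-1}g_i$ have the transition functions $h_{ik}$. The lift of $(h_{ij})$ to $\R^3$ is a coboundary. We therefore obtain a global gauge on $\ep\Z^3$ in which the configuration is $\rho$-periodic, where $\rho$ is the holonomy of $(h_{ij})$. By Lemma \ref{lem:action}, $\bb{A}$ is small and $\|\phi\|\lesssim K$. By Lemma \ref{lem:landau}, the configuration lies in $[\fB_\rho]$.

The required smallness depends on $(h_{ij})$, but finitely many of the resulting neighborhoods cover the set of exact cocycles. We choose $\eta$ accordingly.
\end{proof}

\subsection{The Faddeev-Popov determinant}

The derivative of $A^{\exp\omega}$ at $\omega=0$ is $-D_A\omega$, where
\[
(D_A\omega)_{xy}=\Big(\frac{\ep\ad A_{xy}}2\coth\frac{\ep\ad A_{xy}}2\Big)\frac{\omega_y-\omega_x}\ep+\Big[A_{xy},\frac{\omega_x+\omega_y}2\Big].
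\]
We write $-\dv D_A=\lambda+B(A)$. If $\dv A=0$, then $B(A)$ and its adjoint annihilate constants. We fix a small dyadic number $k_0$, which will be chosen in Section \ref{sec:flow}. We let $\Gamma(A)$ be the Taylor polynomial of degree $n_0$ in $A$ of $\Tr\log(1+\lambda^{-1}(1-p_{k_0})B(A))$. Finally, $j(A)$ is the density of $dU$ in the coordinates $A$, normalized by $j(0)=1$.

\begin{proposition}[Measure in a chart]\label{prop:FP}
Let $E\subseteq\fB_\rho$ be a $G_\rho$-invariant Borel set and let $F\ge0$ be gauge invariant. Then
\[
\int_{[E]}F\,dU\,d\phi=e^{\ext}\,\frac{\det'(\lambda_\g)^{1/2}}{\vol(G_\rho)}\int_EF(X)\,j(A)\,e^{\Gamma(A)+O_\rho(\|A\|)}\,dX .
\]
Here $\lambda_\g$ acts on $\rho$-periodic $\g$-valued functions and $\det'$ omits the kernel. Both $dX$ and $\vol(G_\rho)$ are induced by the $L^2(\T)$-metric.
\end{proposition}

\begin{proof}
Let $\mathcal{G}$ be the group of $\rho$-periodic gauge transformations. Its volume is $e^{\ext}$. By Lemma \ref{lem:transition}(ii), the map $(g,X)\mapsto X^g$ is injective on $(\mathcal{G}\times E)/G_\rho$. Its Jacobian is the determinant of $D_A$ followed by the projection onto exact one-forms. This equals $\det'(\lambda_\g)^{1/2}\det(1+\mathcal{K})$, where $\mathcal{K}:=\lambda^{-1/2}B(A)\lambda^{-1/2}$. It remains to show that $\log\det(1+\mathcal{K})=\Gamma(A)+O(\|A\|)$.

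Let $\mathcal{K}_n$ be the part of $\mathcal{K}$ of degree $n$ in $A$. We claim that its Schatten norm with exponent $\max(10/n,1)$ is at most $(C\|A\|)^n$. For $n\ge2$, this holds because the operator norm is at most $(C\ep^\alpha\|A\|)^n$ and the rank is $O(\ep^{-3})$. For $n=1$, the condition $\dv A=0$ shows that the linear part of $B(A)$ is $\omega\mapsto-(2\ep)^{-1}\sum_{y\sim x}[A_{xy},\omega_y]$, which is symmetric. Consider its block between dyadic frequencies $M\le N$. By symmetry, we may place the divergence on the factor of frequency $M$. Only frequencies $O(N)$ of $A$ contribute, and a smooth projection of $A$ to these frequencies is bounded by $CN^\beta\|A\|$. The corresponding block of $\mathcal{K}_1$ thus has norm $O(N^{-\alpha}\|A\|)$ and rank $O(M^3)$. Since $3/10<\alpha$, the claim follows.

By H\"older's inequality, the part of $\Tr\log(1+\mathcal{K})$ of degree $n\ge10$ is at most $(C\|A\|)^n$. In degrees $n\le n_0$, replacing $\lambda^{-1}$ by $\lambda^{-1}(1-p_{k_0})$ costs $O(\|A\|)$, since $p_{k_0}$ has bounded trace norm.
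\end{proof}

\section{The effective action}\label{sec:flow}

A \emph{source} $J$ assigns to each site a pair $(J^\phi_x,J^A_x)$ of $G$-invariant quadratic forms on $\V$ and $\g$. We write
\[
J(X):=\ep^3\sum_x\Big(J_x^\phi(\phi_x)+\frac12\sum_{y\sim x}J_x^A(A_{xy})\Big),\qquad S^J:=S_0+J .
\]
The goal of this section is the following proposition, in which $\hbar\le1$.

\begin{proposition}[Effective action]\label{prop:effective}
There are constant sources $\mathbf{k}_1$ and $\mathbf{k}_2(\ep)$, with $|\mathbf{k}_2(\ep)-\mathbf{k}_2(\ep')|\lesssim|\log(\ep/\ep')|$, and polynomials $V_s=\sum_{a=1}^{n_0}V_s^a$ in $(X,J,\hbar)$, for $\ep\le s\le k_0$, with the following properties. The kernels of $V_s$ are defined on $\ep\Z^3$, are invariant under translations and under $G$, and have range less than $1/4$. They therefore define functions on every $\cH_\rho$. Uniformly for bounded $\tn{X}_s$ and $|J|_1$, we have:
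\begin{enumerate}[label=(\roman*)]
\item (Initial condition) With $\mathbf{k}:=\hbar\ep^{-1}\mathbf{k}_1+\hbar^2\mathbf{k}_2(\ep)$,
\[
V_\ep(X)+\tfrac12\|\nabla X\|_{L^2}^2=S^{J+\mathbf{k}}(X)-\hbar\log j(A)-\hbar\Gamma(A)+O(\ep^{200}).
\]
\item (Flow equation) With $D$ denoting the derivative in $X$,
\begin{equation}\label{eq:flowV}
\partial_sV_s^a=\frac\hbar2\Tr(\dot C_sD^2V_s^a)-\frac12\sum_{a'+a''=a}\langle DV_s^{a'},\dot C_sDV_s^{a''}\rangle .
\end{equation}
\item (Drift and remainder) We have $|DV_s^a(X)[\sigma]|\lesssim s^{1/2}$ for $\sigma\in\{\sigma_{s,z},\sigma'_{s,z}\}$. The remainder $H_s:=\frac12\sum_{a'+a''>n_0}\langle DV_s^{a'},\dot C_sDV_s^{a''}\rangle$ satisfies $|H_s|\lesssim s^{199}+\hbar s^{-3/4}$.
\item (Size) Let $V_s^{\cl}$ be the value of $V_s$ at $\hbar=0$. Then
\[
V_s=e_s|\T|+\langle b_s,J\rangle+V_s^{\cl}+\hbar R_s ,
\]
where the constants $e_s,b_s$ depend only on $(s,\ep,\hbar)$. Together with all their derivatives in $(X,J)$, we have $V_s^{\cl}=O(s^{-4})$ and $R_s=O(s^{-5})$.
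\end{enumerate}
\end{proposition}

The counterterms $k_1,k_2$ in \eqref{eq:measure} are the $\phi$-components of $\mathbf{k}_1,\mathbf{k}_2$. The measure \eqref{eq:measure} has no counterterm for $A$. It therefore corresponds to the source
\begin{equation}\label{eq:kappa}
J=P+\kappa,\qquad\text{where }\kappa=\kappa(\ep,\hbar):=-\mathbf{k}^A .
\end{equation}
At this stage, $\kappa$ could diverge as $\ep\to0$. This will be ruled out in Corollary \ref{cor:ward}.

\subsection{Perturbative bounds}

We introduce $\g$-valued Grassmann fields $c,\bar c$, which only serve to organize formal power series. Let $W_\ep$ be the Taylor series of
\[
S^{J+\mathbf{k}}(X)-\tfrac12\|dA\|_{L^2}^2-\tfrac12\|\nabla\phi\|_{L^2}^2-\hbar\log j(A)+\langle\bar c,B(A)c\rangle
\]
on $\ep\Z^3$, where $A$ need not be divergence-free. Let $e^{-W_s/\hbar}$ be the formal convolution of $e^{-W_\ep/\hbar}$ with the Gaussian of covariance $\hbar\int_\ep^s\dot C_u\,du$ in the fields $(A,\phi,c,\bar c)$. Then $W_s$ solves Polchinski's equation
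\begin{equation}\label{eq:flowW}
\partial_sW_s=\frac\hbar2\Tr(\dot C_sD^2W_s)-\frac12\langle DW_s,\dot C_sDW_s\rangle ,
\end{equation}
where $D$ now also acts on the ghosts, with the usual signs.

Let $W_s^{n,l,j}$ be the multilinear form which is the coefficient of $\hbar^l$ with $n$ fields and $j$ sources. Its \emph{order} is $n+2l+2j-2\ge1$, and its \emph{dimension} is $\mathsf{d}=n+l+2j$. The first term in \eqref{eq:flowW} preserves the order and the second term adds orders. Thus \eqref{eq:flowW} determines the forms recursively, by increasing order and, within each order, by decreasing $n$. By induction, they have the following properties.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} $W_s^{n,l,j}$ has range $O(s)$.
\item\label{W2} It is invariant under lattice translations, the symmetries of the cube, constant gauge transformations, and $\phi\mapsto-\phi$. It contains equally many $c$ and $\bar c$.
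\item\label{W3} It vanishes if all $A$-arguments are divergence-free, one ghost argument is constant, and some argument has compact support.
\end{enumerate}
Property \ref{W3} propagates because the one-forms $\sigma,\sigma'$ are divergence-free.

For a form $W$ of range $O(s)$, we let $\|W\|_s$ be the supremum of $s^{-3}|W(f_1,f_2,\dots)|$ over arguments with $|f_i|_s\le1$, at least one of which is supported in a ball of radius $s$. We say that $W$ \emph{vanishes on constants} if it is zero whenever one argument has compact support and all others are constant. For $t\ge s$, a partition of unity on scale $s$ gives
\begin{equation}\label{eq:localization}
\|W\|_t\lesssim\|W\|_s,\qquad\text{and}\qquad \|W\|_t\lesssim(s/t)\|W\|_s\ \text{ if $W$ vanishes on constants.}
\end{equation}
For the second bound, one subtracts from each remaining argument its value at the center of the piece.

Now let $W$ be bilinear in the fields, contain no source, and satisfy \ref{W2} and \ref{W3}. On constants, it agrees with a constant source $\operatorname{Loc}W$ of size $O(\|W\|_s)$. Indeed, the symmetries exclude all mixed terms, and \ref{W3} excludes a ghost term. If links are placed at their midpoints, then the first moments of the kernel vanish by inversion symmetry. We may thus subtract affine functions instead of constants, and obtain
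\begin{equation}\label{eq:localization2}
\|W-\operatorname{Loc}W\|_t\lesssim(s/t)^2\|W\|_s .
\end{equation}

\begin{lemma}[Power counting]\label{lem:power}
One can choose $\mathbf{k}_1$ and $\mathbf{k}_2(\ep)$ as in Proposition \ref{prop:effective} so that, unless $n=0$ and $j\le1$,
\[
\|W_s^{n,l,j}\|_s\lesssim s^{\mathsf{d}-4}\log^C(2/s)\qquad\text{for }\ep\le s\le1 .
\]
For $l\le1$, the bound holds without the logarithm and for all $s\ge\ep$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:frd}, contracting two arguments of a form with $\dot C_s$ multiplies its norm by $O(s^{-2})$. Joining two forms by $\dot C_s$ gives $O(s)$ times the product of their norms. The inductive hypothesis therefore yields
\[
\|\partial_sW_s^{n,l,j}\|_s\lesssim s^{\mathsf{d}-5}\log^C(2/s).
\]
There is no logarithm if $l\le1$ or $(n,l,j)=(2,2,0)$, since then only forms with $l\le1$ contribute. Apart from the counterterms, the initial values are $O(\ep^{\mathsf{d}-4})$ in $\|\cdot\|_\ep$. If $\mathsf{d}>4$, we integrate and use the first bound in \eqref{eq:localization}.

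It remains to treat $\mathsf{d}\le4$. Forms with $l=0$ have $n\ge2$. Forms with odd $n$ vanish on constants by \ref{W2}, and in particular $W^{1,l,0}=0$. The forms with indices $(2,0,1)$ and $(3,0,0)$ do not depend on $s$. The first is bounded, and the second satisfies the claim by \eqref{eq:localization}. For $(3,1,0)$, $(1,1,1)$, and $(4,0,0)$, the derivative $\partial_sW_s$ vanishes on constants. In the last case, this is because $\sigma$ and $\sigma'$ have mean zero. By \eqref{eq:localization}, its integral up to scale $t$ is at most $C\int_\ep^ts^{-1}(s/t)\,ds\lesssim1$.

For $(2,1,0)$ and $(2,2,0)$, the non-local parts satisfy the claim by \eqref{eq:localization2}. We choose the counterterms so that
\[
\operatorname{Loc}W_t^{2,1,0}=-\int_t^\infty\operatorname{Loc}\partial_sW_s^{2,1,0}\,ds,\qquad \operatorname{Loc}W_t^{2,2,0}=-\int_t^1\operatorname{Loc}\partial_sW_s^{2,2,0}\,ds .
\]
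These are $O(1/t)$ and $O(\log(1/t))$. By scaling, the two integrands are $\ep^{-2}$ and $\ep^{-1}$ times functions of $s/\ep$. This gives the stated dependence of the counterterms on $\ep$.
\end{proof}

\subsection{Integrating out the ghosts}

\begin{proof}[Proof of Proposition \ref{prop:effective}]
Take the formal expectation of $e^{-W_s/\hbar}$ over the ghosts, with covariance $\hbar\int_s^{k_0}\dot C_u\,du$. We let $V_s^a$ be the part of order $a$ of $-\hbar$ times its logarithm. Gaussian convolutions commute, so $V_s$ arises from $V_\ep$ by convolution in $X$ alone. This proves (ii). At $s=\ep$, the ghost integral produces $-\hbar\Gamma$. Since $|\ep X|\lesssim\ep^\alpha$, the omitted Taylor terms are $O(\ep^{\alpha n_0-4})$, which proves (i). The range of $V_s$ is $O(k_0)$, and we fix $k_0$ so that it is less than $1/4$.

The polynomial $V_s^a/\hbar$ is a finite sum over connected graphs. The vertices are terms of $W_s/\hbar$ whose orders add up to $a$, and the lines are ghost covariances. We claim that
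\begin{equation}\label{eq:gradient}
|DV_s^a(X)[\sigma]|\lesssim\big(s^{\alpha(a+1)}+\hbar s^{1+\min(3,\alpha(a-1))}\big)\log^C(2/s).
\end{equation}
This implies (iii), since in each term of $H_s$ one factor has order greater than $n_0/2$.

In the proof of \eqref{eq:gradient}, we omit logarithms. We measure the norm $|\cdot|_s$ of fields in units of $s^{-1}$ and that of sources in units of $s^{-2}$. In these units, $X$, $J$, and $\sigma$ have sizes $s^\alpha$, $s^2$, and $s$. By Lemma \ref{lem:power}, a vertex with $l$ loops is $O((\hbar s)^{l-1})$ if its arguments have unit size and one of them is supported in a ball of radius $O(s)$. For graphs without lines, this gives the first term in \eqref{eq:gradient}. In the remaining graphs, we split every line into dyadic scales and let $k$ be the largest scale which occurs. The graph then lies within distance $O(k)$ of the support of $\sigma$.

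\emph{Step 1: Decomposition of $X$.} In this region, $A=d^*\psi$ for a two-form with $|\psi|_s\lesssim k^\alpha$. For the part $(1-p_k)A$, we take $\psi=\sum_{u<k}d\lambda^{-1}(p_u-p_{2u})A$. Its terms are $O(u^\alpha)$ for $u\ge s$ and $O(us^{-\beta})$ for $u<s$. The part $p_kA$ is divergence-free with $|p_kA|_k\lesssim k^{-\beta}$, and we obtain its potential by summing along coordinate lines. Let $(\chi_y)$ be a partition of unity on a grid of mesh comparable to $s$. Then $X=\sum_yX_y$ in our region, where $X_y:=(d^*(\chi_y\psi),\chi_y\phi)$. Each $X_y$ is divergence-free and has size $O(k^\alpha)$ in our units.

\emph{Step 2: Vertices.} We assign a grid point $y$ to each vertex. The vertex containing $\sigma$ is already localized. At any other vertex with an $X$-argument, we decompose one such argument as in Step 1. At a vertex without $X$-arguments, we multiply one ghost argument by $\chi_y$. By \ref{W3}, we may subtract from every other ghost argument its value at $y$. For an argument which comes from a line of scale $u$, this gains a factor $s/u$. We credit this gain to all ghost arguments, and charge a factor $k/s$ to each vertex without $X$-arguments.

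Consider a vertex of order $o$ with $b$ arguments $X$, $2q\ge2$ ghosts, $l$ loops, and $j$ sources. We attach to it a factor $(\hbar s)^q$, which comes from the lines in Step 3. Its weight is then $(\hbar s)^{l+q-1}k^{\alpha b}s^{2j}$, times $k/s$ if $b=0$. In the latter case, $l+q-1+j\ge1$. The weight is therefore at most $k^{\alpha o}$ in all cases. For the vertex containing $\sigma$, it is at most $s\,k^{\alpha(o-1)}$.

\emph{Step 3: Lines.} By Lemma \ref{lem:frd}, a line of scale $u$ with given endpoints is $\hbar/u$ times an average of tensor products of functions with $|\cdot|_u\lesssim1$. In our units, and with the two gains from Step 2, it contributes $\hbar s\,(s/u)^3$. It vanishes unless its endpoints are within distance $O(u)$. Summing over one endpoint thus cancels the factor $(s/u)^3$.

All vertices have even degree, so no line is a bridge. We may therefore sum the positions along a spanning tree which avoids one line of scale $k$. This line keeps its factor $(s/k)^3$. The graph is bounded by $\hbar s\,(s/k)^3k^{\alpha(a-1)}$, and summation over the scales proves \eqref{eq:gradient}.

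\emph{Step 4: Proof of (iv).} The forms $W_s^{0,l,0}$ and $W_s^{0,l,1}$ give $e_s$ and $b_s$. The other graphs without lines are $O(\hbar(\hbar s)^{l-1}s^{-3})$. In a graph with lines, we choose a root vertex and localize one of its ghost arguments. This costs at most $1/s$, and there are $O(s^{-3})$ positions. Steps 1--3 then give $O(\hbar s^{-4})$, again up to logarithms. This proves the bounds on $V_s^{\cl}$ and $R_s$. Both are polynomials of bounded degree, so the bounds on their derivatives follow.
\end{proof}

\section{Small-field integrals}\label{sec:small}

In this section, $(\ep,\hbar)\to(0,0)$, the twist $\rho$ is fixed, and $P\in\mathcal{P}$. We let $t$ be the smallest dyadic number with $t\ge\max(\ep,\hbar^{1/100})$, and we set
\[
\mathrm{err}:=t^{200}/\hbar+t^{1/4}.
\]
Then $\hbar\cdot\mathrm{err}\to0$ in all cases, and $\mathrm{err}\to0$ if $\ep\le\hbar$. We use the source \eqref{eq:kappa}. Until Corollary \ref{cor:ward}, we assume that $|\kappa|\le1$.

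\subsection{Integrating out the short scales}

Let $\mu_s$ be the measure on $\cH_\rho$ which is the product of Lebesgue measure on $\ker\lambda$ and the centered Gaussian measure with covariance $\hbar p_s/\lambda$ on its complement. By Propositions \ref{prop:FP} and \ref{prop:effective}, every $G_\rho$-invariant Borel set $E\subseteq\fB_\rho$ satisfies
\begin{equation}\label{eq:chart}
Z_\T([E])=\cN_\rho\int_Ee^{-V_\ep(X)/\hbar+O(\|A\|+\mathrm{err})}\mu_\ep(dX),
\end{equation}
where
\[
\cN_\rho:=e^{\ext}\,\frac{\det'(\lambda_\g)^{1/2}}{\vol(G_\rho)}\,{\det}'\Big(\frac{\lambda|_{\cH_\rho}}{2\pi\hbar}\Big)^{-1/2}.
\]
Uniformly in $\ep$, we have
\begin{equation}\label{eq:prefactor}
\log\cN_\rho=\ext+O_\rho(\log\hbar^{-1}).
\end{equation}
To see this, note that the non-zero spectrum on divergence-free one-forms consists of two copies of that of $\lambda_\g$, and insert $\log\lambda=\int_0^\infty(e^{-u}-e^{-u\lambda})\,du/u$. For $u\le1$, the method of images gives $\Tr e^{-u\lambda}=\ext+O(u)$. For $u\ge1$, the non-zero modes decay exponentially.

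Let $(X_s)_{\ep\le s\le t}$ be the process which starts from $X_t=Y\sim\mu_t$ and, as $s$ decreases, has independent Gaussian increments with covariance $\hbar\dot C_s\,ds$. Then $X_\ep\sim\mu_\ep$. We call a path \emph{tame} if $\sup_s\tn{X_s}_s\le K_2$, where $K_2$ is a large multiple of $K_1$.

\begin{lemma}[Girsanov transformation]\label{lem:girsanov}
For $\tn{Y}_t\le K_2$, there is a probability measure $\mathbb{Q}_Y$ on paths starting from $Y$ such that, for each fixed $\theta\in(0,1)$,
\begin{equation}\label{eq:Qtail}
\mathbb{Q}_Y\Big(\sup_s\tn{X_s-Y}_s>\theta\Big)\le2\exp\big(-c\theta^2t^{-1/4}/\hbar\big).
\end{equation}
Furthermore, uniformly over Borel sets $E\subseteq\fB_\rho$,
\begin{equation}\label{eq:girsanov}
\int_Ee^{-V_\ep/\hbar}d\mu_\ep=e^{O(\mathrm{err})+o(1)}\int e^{-V_t(Y)/\hbar}\,\mathbb{Q}_Y(\text{tame},\ X_\ep\in E)\,\mu_t(dY).
\end{equation}
This remains true if we add the condition $\tn{Y-p_tX_\ep}_t\le\hbar^{1/4}$ to the event.
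\end{lemma}

\begin{proof}
If $Z=d^*\psi$ and $|Z|_u+u^{-1}\|\psi\|_{L^\infty}\le a$, then $\tn{Z}_s\lesssim u^\beta a$ for $s\le2u$. The Gaussian increments over $[u,2u]$ have this form with $\E a\lesssim\hbar^{1/2}u^{-1/2}\log(2/u)$, by the standard bound for suprema of smooth Gaussian fields and Doob's inequality. Hence
\begin{equation}\label{eq:noise}
\E\sup_s\tn{X_s-Y}_s\lesssim\hbar^{1/2}t^{1/8}.
\end{equation}
In the same way, the Gaussian part of $Y$ has expected $\tn{\cdot}_t$-norm $O(\hbar^{1/2})$. The process $X_s-p_sX_\ep$ is independent of $X_\ep$, and by these bounds its size is $O(\hbar^{1/2})$. Conditionally on any $X_\ep\in\fB_\rho$, the path is therefore tame and satisfies the additional condition with probability $1-o(1)$. We may thus insert these events on the left-hand side of \eqref{eq:girsanov}.

By It\^o's formula and \eqref{eq:flowV}, with all integrals taken in the direction of the process,
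\[
V_\ep(X_\ep)-V_t(Y)=\int\langle DV_s,dX_s\rangle+\frac12\int\langle DV_s,\dot C_sDV_s\rangle\,|ds|-\int H_s\,|ds| .
\]
On tame paths, the last integral is $O(\hbar\cdot\mathrm{err})$. After multiplication by $-1/\hbar$, the first two terms are the logarithm of the Girsanov density for the drift $-\dot C_sDV_s(X_s)$. We let $\mathbb{Q}_Y$ be the law with this drift, switched off once $\tn{X_s}_s$ exceeds $2K_2$. This proves \eqref{eq:girsanov}.

By Lemma \ref{lem:frd} and Proposition \ref{prop:effective}(iii), the drift at time $u$ has the form $d^*\psi$ with $a\lesssim u^{-3/2}$. Its total effect is $O(\int_0^tu^{\beta-3/2}du)=O(t^{1/6})$. Now \eqref{eq:Qtail} follows from \eqref{eq:noise} and Gaussian concentration.
\end{proof}

We let $\Phi(Y):=V_t^{\cl}(Y)+\frac12\langle Y,\lambda p_t^{-1}Y\rangle$, and we write $\dist_t$ for the distance in $\tn{\cdot}_t$.

\begin{lemma}[Reduction to the classical action]\label{lem:reduction}
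If $F$ is a Borel set which is bounded in $\tn{\cdot}_t$, then
\begin{equation}\label{eq:borell}
\hbar\log\int_Fe^{-V_t^{\cl}/\hbar}d\mu_t\le-\inf\big\{\Phi(Y)\colon\dist_t(Y,F)\le C\hbar^{1/2}\big\}+O(\hbar^{1/2}t^{-4}).
\end{equation}
If $\tn{Y}_t$ is bounded, then there is an $X\in\cH_\rho$ with $\|X-Y\|\lesssim t^{1/6}$ and
\begin{equation}\label{eq:classicalflow}
\Phi(Y)\ge S^J(X)+c\,\tn{Y-p_tX}_t^2-O(t^{200}).
\end{equation}
\end{lemma}

\begin{proof}
Fix the component in $\ker\lambda$. The ball of radius $C\hbar^{1/2}$ has Gaussian measure at least $1/2$. By Borell's isoperimetric inequality \cite{Bor75}, any Borel set $F'$ therefore has Gaussian measure at most $\exp(-\inf\langle Y,\lambda p_t^{-1}Y\rangle/2\hbar)$, where the infimum is over $\dist_t(Y,F')\le C\hbar^{1/2}$. We apply this to the $O(\hbar^{-1/2}t^{-4})$ slices of $F$ on which $V_t^{\cl}$ varies by at most $\hbar^{1/2}$. Since $V_t^{\cl}$ has Lipschitz constant $O(t^{-4})$, we obtain \eqref{eq:borell}.

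Next, let $X$ be the endpoint of the path from $Y$ with drift $-\dot C_sDV_s^{\cl}$ and no noise. As above, this path stays within $O(t^{1/6})$ of $Y$. The chain rule and \eqref{eq:flowV} at $\hbar=0$ give
\[
V_t^{\cl}(Y)=V_\ep^{\cl}(X)+\frac12\int_\ep^t\langle DV_s^{\cl},\dot C_sDV_s^{\cl}\rangle\,ds+O(t^{200}).
\]
By Cauchy-Schwarz, the integral is at least $\langle X-Y,\lambda(1-p_t)^{-1}(X-Y)\rangle$. The zero modes of $X$ and $Y$ agree. For each other mode,
\[
\frac{|Y|^2}{p_t}+\frac{|X-Y|^2}{1-p_t}\ge|X|^2+\frac{|Y-p_tX|^2}{p_t}.
\]
Finally, $\tn{h}_t^2\lesssim\langle h,\lambda p_t^{-1}h\rangle$ for $h\perp\ker\lambda$, because the Gaussian with covariance $p_t/\lambda$ has bounded expected norm. This proves \eqref{eq:classicalflow}.
\end{proof}

\subsection{The Laplace principle}

We first record two properties of the classical action. Clearly, $S_P\ge|\T|\min(\cU_4+P)$.

\begin{lemma}[Classical action]\label{lem:classical}\leavevmode
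\begin{enumerate}[label=(\roman*)]
\item On bounded subsets of $(\cH_\rho,\|\cdot\|)$, we have $S^J(X)\ge c\|X\|_{H^1}^2-C$.
\item Let $\ep_n\to0$ and $P_n\to P$. Let $X_n\in\cH_\rho$ be bounded with $S_{P_n}(X_n)\to|\T|\min(\cU_4+P)$, and let $X_n'\in\cH_\rho$ satisfy $\|X_n'-X_n\|\to0$. Then there are a minimizer $w$ of $\cU_4+P$, a twist $\rho'$ fixing $w$, and a smooth $g\colon\R^3\to G$ which maps $\rho$-periodic fields to $\rho'$-periodic fields, such that along a subsequence
\[
\bb{(A_n')^g}+\|(\phi_n')^g-w\|\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\ep^{-2}(U_\square-1)=dA+O(|A|^2)$ and $\ep^{-1}(U_{xy}\phi_y-\phi_x)=\nabla\phi+O(|A||\phi|)$. Thus $S^J\ge\frac14\|\nabla X\|_{L^2}^2-C\|X\|_{L^4}^4-C$, and (i) follows from \eqref{eq:GN} with small $k$.

In (ii), the $X_n$ are bounded in $H^1$. Along a subsequence, their interpolations converge to some $(A,\phi)$, weakly in $H^1$ and strongly in $L^5$. Lower semicontinuity gives $F_A=0$ and $D_A\phi=0$, and shows that $\phi$ minimizes the potential pointwise. Since also $\dv A=0$, elliptic regularity shows that $A$ is smooth. Hence a smooth $g$ on $\R^3$ transforms $(A,\phi)$ into $(0,w)$. It satisfies $g(x+n)=\rho'(n)g(x)\rho(n)^{-1}$ for a twist $\rho'$ fixing $w$. The lattice configuration $(0,w)^{g^{-1}}$ differs from $(A,\phi)$ by $O(\ep_n)$ in $C^1$. Its distance to $X_n'$ in the norm $\bb{A}+\|\phi\|$ thus tends to zero. We conclude using Lemma \ref{lem:action}.
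\end{proof}

\begin{proposition}[Laplace principle]\label{prop:laplace}
There is a number $e=e(\ep,\hbar,P)$, affine in $P$ and independent of $\T$ and $\rho$, with the following property. Fix $\theta\in(0,1)$. Uniformly over $G_\rho$-invariant Borel sets $E\subseteq\fB_\rho$,
\begin{equation}\label{eq:upper}
\hbar\log Z_\T([E])-e|\T|\le-\min\Big(\inf_{E^\theta}S^J,\ \theta^{-1}\Big)+o(1),
\end{equation}
where $E^\theta$ is the $\theta$-neighborhood of $E$ in $(\cH_\rho,\|\cdot\|)$. If $E$ contains the $\theta$-ball around a constant field $X_0$, then
\begin{equation}\label{eq:lower}
\hbar\log Z_\T([E])-e|\T|\ge-S^J(X_0)-o(1).
\end{equation}
\end{proposition}

\begin{proof}
We use \eqref{eq:chart}, \eqref{eq:prefactor}, \eqref{eq:girsanov}, and Proposition \ref{prop:effective}(iv), and collect all extensive terms in $e$. Since $\hbar R_t=o(1)$, we may replace $V_t$ by $V_t^{\cl}$. The contribution of $Y\in E^{\theta/2}$ is bounded by Lemma \ref{lem:reduction}. The integral of $e^{-V_t^{\cl}/\hbar}$ over all $\tn{Y}_t\le K_2$ is at most $e^{C/\hbar}$, by Lemmas \ref{lem:reduction} and \ref{lem:classical}(i). By \eqref{eq:Qtail}, the contribution of $Y\notin E^{\theta/2}$ is therefore eventually smaller than $e^{-1/(\theta\hbar)}$. This proves \eqref{eq:upper}.

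For \eqref{eq:lower}, we restrict to $\tn{Y-X_0}_t\le C\hbar^{1/2}$. This set has $\mu_t$-measure at least $\hbar^C$, and on it the probability in \eqref{eq:girsanov} tends to one. At a constant field, the gradients in \eqref{eq:flowV} are constant and are annihilated by $\dot C_s$. Hence $V_t^{\cl}(X_0)=V_\ep^{\cl}(X_0)=S^J(X_0)+o(1)$.
\end{proof}

We now use gauge invariance to remove the assumption on $\kappa$.

\begin{corollary}[Ward identity]\label{cor:ward}
We have $\kappa(\ep,\hbar)\to0$ as $(\ep,\hbar)\to(0,0)$.
\end{corollary}

\begin{proof}
Suppose not. The function $\kappa(\ep,\cdot)$ is continuous and vanishes at zero. After decreasing $\hbar$, we therefore find a sequence along which $|\kappa|\le1$ and $\kappa\to\kappa_\infty\ne0$.

Take $\T=(\R/\Z)^3$ and $P=0$, which we may assume to lie in $\mathcal{P}$. Let $a\in\g$ be small and let $X_0:=(a\,dx_1,0)\in\fB_1$. The gauge transformation $g(x)=e^{x_1a}$ maps $X_0$ to zero. It maps periodic fields to $\rho$-periodic ones, where $\rho(n)=e^{n_1a}$. Let $E_\theta\subseteq\fB_1$ be the $\theta$-neighborhood of the $G$-orbit of $X_0$, and let $E'_\theta\subseteq\fB_\rho$ be the $\theta$-ball around zero. By Lemmas \ref{lem:action} and \ref{lem:landau}, for small $\theta$,
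\[
[E_\theta]\subseteq[E'_{C\theta}]\qquad\text{and}\qquad[E'_\theta]\subseteq[E_{C\theta}].
\]
By Lemma \ref{lem:classical}(i) and \eqref{eq:GN}, a field with bounded action which is within $2\theta$ of a constant is within $O(\theta^{1/2})$ of it in $L^2$. Since $S_0\ge0$, Proposition \ref{prop:laplace} shows that, up to errors $O(\theta^{1/2})+o(1)$,
\[
\hbar\log Z_\T([E_\theta])=e-\kappa_\infty(a)\qquad\text{and}\qquad\hbar\log Z_\T([E'_\theta])=e .
\]
Thus $\kappa_\infty(a)=0$ for all small $a$, which is a contradiction.
\end{proof}

In view of Lemma \ref{lem:classical}(i), we may from now on replace $S^J$ by $S_P$ in Proposition \ref{prop:laplace}.

\subsection{One-loop asymptotics}

We now use Hypothesis \ref{hyp}. Fix $\ell\ge1$, let $w:=\ell v$, and let $P=\ell^2P_0+O(\hbar^2)$. Let $\mathcal{M}$ be the list of the classical masses multiplied by $\ell$, in which each vector mass appears twice. Let $E_\theta\subseteq\fB_1$ be the $\theta$-neighborhood of the orbit $Gw$ of constant fields $(0,gw)$. For smooth $f$, we let $f^\ep(x)$ be the average of $f$ over $x+[-\ep,\ep]^3$.

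\begin{proposition}[One-loop asymptotics]\label{prop:oneloop}
Let $f\in C^\infty(\T)$ have mean zero and let $\theta>0$ be small. As $\hbar\to0$ with $\ep\le\hbar$,
\begin{equation}\label{eq:oneloop}
\begin{aligned}
&\log\Big(Z_\T\,\E_\T\big[e^{\hbar^{-1/2}\langle f^\ep,|\phi|^2\rangle}\mathbf{1}_{[E_\theta]}\big]\Big)\\
&\qquad=\ext+|\T|\sum_{m\in\mathcal{M}}\sum_{n\ne0}\frac{(1+m|n|)e^{-m|n|}}{4\pi|n|^3}+\frac12\Sigma_\T(f)+O(\theta)+o(1).
\end{aligned}
\end{equation}
Here $n$ ranges over the period lattice, the term $\ext$ does not depend on $f$ or $\theta$, and $\Sigma_\T(f):=4\langle fw,(-\Delta+\ell^2\cU''(v))^{-1}fw\rangle_{L^2(\T)}$.
\end{proposition}

\begin{proof}
Let $J_0:=\ell^2P_0+\kappa$. We apply \eqref{eq:chart} and \eqref{eq:girsanov} with the source $J=J_0-\hbar^{1/2}f^\ep|\cdot|^2+O(\hbar^2)$. Since $f$ has mean zero, the term $\langle b_t,J\rangle$ is extensive and independent of $f$. We recall that $t\sim\hbar^{1/100}$.

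\emph{Step 1: Localization.} Write a field near $Gw$ as $g(w+Z)$, where $g\in G$ and the mean of $Z^\phi$ is orthogonal to $\g w$. Since $\dv Z^A=0$, the mixed term $\langle\nabla Z^\phi,Z^Aw\rangle$ vanishes. The Hessian of $S^{J_0}$ at $w$ is therefore $\|\nabla Z\|_{L^2}^2+\mathcal{Q}(Z)$, where
\[
\mathcal{Q}(Z):=\|Z^Aw\|_{L^2}^2+2\kappa(Z)+\ell^2\langle Z^\phi,\cU''(v)Z^\phi\rangle .
\]
By Hypothesis \ref{hyp} and Corollary \ref{cor:ward}, this Hessian is at least $c\|Z\|_{H^1}^2$. The higher-order terms are $O(\|Z\|_{H^1}\|Z\|_{L^4}^2+\|Z\|_{L^4}^4)$, which is $O(\|Z\|\,\|Z\|_{H^1}^2)$ by \eqref{eq:GN}. Thus $S^{J_0}(X)-S^{J_0}(w)\gtrsim\dist_{H^1}(X,Gw)^2$ whenever $X$ is within $O(\theta)$ of $Gw$.

The additional condition in Lemma \ref{lem:girsanov} places $Y$ within $O(\theta)$ of $Gw$. By \eqref{eq:classicalflow} for the source $J_0$, we then have
\[
\Phi(Y)\ge S^{J_0}(w)+c\dist_t(Y,Gw)^2-O(\hbar^2).
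\]
Replacing $J_0$ by $J$ and including $\hbar R_t$ changes the action by $O(\hbar^{1/2}t^{-5})$, which is much smaller than $\hbar^{2/5}$. By \eqref{eq:borell}, the region $\dist_t(Y,Gw)\ge\hbar^{1/5}$ carries a factor $\exp(-c\hbar^{-3/5})$. The remaining region, which we evaluate below, carries a factor of at least $\exp(-Ct^{-5})$. We may therefore restrict to $\tn{Z}_t\lesssim\hbar^{1/5}$. There, the probability $\mathbb{Q}_Y(\text{tame},X_\ep\in E_\theta)$ tends to one.

\emph{Step 2: Expansion of the effective action.} We expand around $(w,J_0)$. At $s=\ep$, the terms of order greater than two contain at least three factors of $A$, and the term of order one vanishes to second order on $\cH_1$. The $X$-gradient of each $V_\ep^{\cl,a}$ thus vanishes at $(w,J_0)$. By \eqref{eq:flowV} and induction on $a$, the same holds for all $s$. It follows that the value and the first derivatives of $V_s^{\cl}$ do not depend on $s$. Moreover, the second derivatives in $(Z,\hbar^{1/2})$ evolve by products of second derivatives joined by $\dot C_s$. Since $\|\dot C_s\|_{L^2\to L^2}\lesssim s$, they change by $O(t^2)$ as forms on $L^2\times\R$.

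The quantity $R_t(w,J_0)$ is extensive, by translation invariance and the finite range. We use Proposition \ref{prop:effective}(iv) for the Taylor remainders, together with $\|Z\|_{L^2}\lesssim t^{-\beta}\tn{Z}_t$. This gives
\[
\frac{V_t(w+Z)}\hbar=\ext+\frac{\mathcal{Q}(Z)}{2\hbar}-\frac{2\langle f^\ep w,Z^\phi\rangle}{\hbar^{1/2}}+O\big(t^{2\alpha}+\hbar^{1/5}t^{-5}\big)\Big(1+\frac{\tn{Z}_t^2}\hbar\Big).
\]
Under the Gaussian measure proportional to $e^{-\mathcal{Q}/2\hbar}\mu_t$ on our slice, the variable $\hbar^{-1/2}\tn{Z}_t$ has uniformly Gaussian tails. We may therefore drop both the error term and the restriction on $Z$, at the cost of a factor $1+o(1)$. The linear term contributes $\exp(\frac12\Sigma_\T(f)+o(1))$.

\emph{Step 3: The Gaussian integral.} We combine the Gaussian integral with $\cN_1$ and with the volume of the orbit. The Jacobian of $(g,Z)\mapsto g(w+Z)$ is constant up to a factor $1+o(1)$. For the moment, we include the shift $2\kappa$ in the squared vector masses. Let $N:=2\dim\g+\dim\V$.

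At each non-zero momentum, the $\dim\g$ massless modes along $\g w$ cancel against $\det'(\lambda_\g)^{1/2}$. There are two polarizations of $A$, so this momentum contributes
\begin{equation}\label{eq:mode}
(2\pi\hbar)^{N/2}\prod_{m\in\mathcal{M}}(\lambda+p_tm^2)^{-1/2}.
\end{equation}
At zero momentum, $A$ has three components. On the other hand, $G$ acts freely on $Gw$, so $\vol(Gw)/\vol(G)$ is the product of the rescaled vector masses. Hence zero momentum also contributes \eqref{eq:mode}, up to a factor $1+o(1)$. The product of all powers of $2\pi\hbar$ is $e^{\ext}$.

The polynomial $C_{<t}:=(1-p_t)/\lambda$ is $O(\min(t^2,1/\lambda))$. We have
\[
\log(\lambda+p_tm^2)=\log(\lambda+m^2)-m^2C_{<t}+O\big(C_{<t}/(1+\lambda)\big).
\]
The sum of the last term over all momenta is $O(t)$. The sum of $C_{<t}$ is extensive, by the finite range. For the first term, we use the heat kernel representation of the logarithm and the method of images. As $\ep\to0$, the image at $n\ne0$ contributes
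\[
-|\T|\int_0^\infty(4\pi u)^{-3/2}e^{-um^2-|n|^2/4u}\,\frac{du}u=-|\T|\,\frac{(1+m|n|)e^{-m|n|}}{2\pi|n|^3}.
\]
The sum over $n$ is continuous in $m$, so the shift by $\kappa$ disappears in the limit. This proves \eqref{eq:oneloop}.
\end{proof}

\section{Large fields and the mass gap}

In this section, we first show that the charts carry almost all of the measure. We then prove the main theorem.

\subsection{Induction on scales}

Let $\mathcal{P}_0$ be a bounded set of $G$-invariant quadratic forms. We choose the bounded set $\mathcal{P}$ so that it contains the forms $P_\ell$ from \eqref{eq:scaling} for all $P\in\mathcal{P}_0$, $\ep\le\ell\le1$, and $\hbar\le1$.

\begin{proposition}[Large fields]\label{prop:large}
For every unit torus, $\bP_\T(\cC)\to1$ as $(\ep,\hbar)\to(0,0)$, uniformly in $P\in\mathcal{P}_0$.
\end{proposition}

\begin{proof}
Let $\mathcal{I}_\ell$ be the event that the configuration is not regular on $(0,\ell/2)^3$.

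\emph{Step 1: Estimates inside the charts.} We claim that there are $\ep_1,c_1>0$ such that, as $\hbar\to0$ and uniformly in $\ep\le\ep_1$ and $P\in\mathcal{P}$,
\begin{equation}\label{eq:onestep}
\bP_\T(\mathcal{I}_1\cap\cC)\le e^{-c_1/\hbar}\qquad\text{and}\qquad\inf_{e'}\max_\T\big|\log Z_\T(\cC)-e'|\T|\big|=o(1/\hbar).
\end{equation}
By Lemma \ref{lem:classical}(ii), there are $\theta,c_1>0$ such that, for small $\ep$, the action $S_P$ exceeds its minimum by $2c_1$ on the $\theta$-neighborhood of the irregular elements of each of our finitely many charts. The first estimate now follows from \eqref{eq:upper} and from \eqref{eq:lower} at a constant minimizer $(0,w)\in\fB_1$, once $\ep_1$ is small.

It suffices to check the second estimate along sequences for which either $\ep\to0$ or $\ep$ is constant. In the first case, it follows from Proposition \ref{prop:laplace}. In the second case, it follows from the finite-dimensional Laplace method, since $\cC$ contains a neighborhood of a minimizer by Lemma \ref{lem:landau}.

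\emph{Step 2: The initial scales.} Consider the five dyadic scales $\ell$ with $\ep_1/32<\ep/\ell\le\ep_1$. After rescaling, the tori with sides in $\{\ell,2\ell\}$ carry finitely many fixed lattices, and the counterterms tend to zero with $\hbar\ell$. Each minimizer of the lattice action is locally gauge equivalent to some $(0,w)$. A neighborhood of the minimizers therefore consists of regular configurations. By the finite-dimensional Laplace method, there is a constant $0<c\le c_1/2$ such that, for small $\hbar$,
\begin{equation}\label{eq:induction}
\bP_{(\R/\ell\Z)^3}(\mathcal{I}_\ell)\le e^{-c/(\hbar\ell)}\qquad\text{and}\qquad\delta(\ell)\le\frac c{20\hbar\ell}.
\end{equation}

\emph{Step 3: The inductive step.} Assume \eqref{eq:induction} on scale $\ell$, and let $\ell':=32\ell\le1$. By \eqref{eq:chess}, on every larger torus each translate of $\mathcal{I}_\ell$ has probability at most
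\[
\exp\Big(-\frac c{16\hbar\ell}\Big)=\exp\Big(-\frac{2c}{\hbar\ell'}\Big).
\]
We rescale the tori with sides in $\{\ell',2\ell'\}$ to unit tori. By Proposition \ref{prop:gluing} and a union bound,
\begin{equation}\label{eq:outside}
\bP_\T(\cC^c)\le C\exp\big(-2c/(\hbar\ell')\big).
\end{equation}
Together with \eqref{eq:onestep} for the rescaled parameters, this gives \eqref{eq:induction} on scale $\ell'$. The required smallness of $\hbar$ does not depend on $\ell'$. One of the initial scales is a power of $32$, so the induction reaches $\ell'=1$. There, \eqref{eq:outside} is the desired estimate.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\leavevmode

\emph{Step 1: The mass gap.} Fix a large dyadic $\ell$ and let $\hbar\to0$ with $\ep\le\hbar$. We rescale the tori with sides in $\{\ell,2\ell\}$ to unit tori. By \eqref{eq:scaling}, we are then in the setting of Proposition \ref{prop:oneloop}. We claim that $\bP_\T([E_\theta])\to1$ for each $\theta>0$.

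By Proposition \ref{prop:large}, it suffices to consider each chart separately. Since $w$ has trivial stabilizer, the twist $\rho'$ in Lemma \ref{lem:classical}(ii) is trivial. By Lemma \ref{lem:landau}, the fields $X_n'$ in that lemma eventually represent elements of $[E_\theta]$. Hence $S_P$ stays away from its minimum on a neighborhood of the set of points of $\fB_\rho$ which do not represent elements of $[E_\theta]$. The claim follows from Proposition \ref{prop:laplace}.

We now use \eqref{eq:oneloop} with $f=0$ and let $\theta\to0$. This gives
\begin{equation}\label{eq:deltasmall}
\limsup_{\hbar\to0}\ \sup_{\ep\le\hbar}\ \delta(\ell)\le C(1+\ell)e^{-m_{\cl}\ell},
\end{equation}
where $C$ does not depend on $\ell$. Given $m<m_{\cl}$, we choose first $\ell$ and then $\hbar_0$ so that $C_0\delta(\ell)\le e^{-m\ell}\le1/2$. Proposition \ref{prop:doubling} proves \ref{it:gap}.

\emph{Step 2: Exponential moments.} Let $R\ge1$. We claim that, for $\hbar\le\hbar_0(R)$ and all integrable $f$ with $-R\le f\le1$,
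\begin{equation}\label{eq:moments}
\E\exp\big(\cO_\ep(f)/\hbar\big)\le\exp\big(C\|f\|_{L^1}/\hbar\big),
\end{equation}
where $C$ does not depend on $R$. On a large cubic torus, let $F(s):=\hbar|\T|^{-1}\log Z_\T$ for the mass term $P=P_0-s|\cdot|^2$. The function $\pi(s):=F(s)-F(0)-sF'(0)$ is convex and non-negative, and $F'(0)=\E_\T|\phi_x|^2$. By Propositions \ref{prop:laplace} and \ref{prop:large} and by \eqref{eq:extension}, there is a number $\tau$ such that
\[
\pi(s)=\tau s+\min\cU-\min(\cU-s|\cdot|^2)+o(1),
\]
uniformly in $\T$ and $s\in[-R,1]$. The inequalities $\pi(\pm1)\ge0$ give $|\tau|\le C$. Hence $\pi(1)\le C$ and $\pi(-R)\le CR$. By convexity, $\pi(s)\le C|s|$ on $[-R,1]$.

The chessboard estimate for single lattice cells bounds the left-hand side of \eqref{eq:moments} on $\T$ by $\exp(\hbar^{-1}\ep^3\sum\pi(\bar f))$, where $\bar f$ ranges over the cell averages of $f$. This proves \eqref{eq:moments} on $\T$. The resulting uniform integrability allows us to pass to infinite volume.

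\emph{Step 3: Continuum limits.} By \eqref{eq:moments} with $R=1$, all $L^p$-norms of $\cO_\ep(f)$ are at most $C_{p,\hbar}(\|f\|_{L^1}+\|f\|_{L^\infty})$. This gives tightness in $\mathcal{S}'(\R^3)$ and the convergence of moments along convergent subsequences. Every limit inherits reflection positivity, the symmetries of the cube, and invariance under dyadic translations. By the continuity in $f$, it is invariant under all translations.

Translations in $x_1$ therefore induce a strongly continuous, self-adjoint contraction semigroup $e^{-rH}$ on the Osterwalder-Schrader Hilbert space. The bound in \ref{it:gap} passes to the limit for bounded continuous cylinder functions. It shows that the spectral measure of each centered cylinder function is supported in $[m,\infty)$. These functions are dense in the orthogonal complement of the vacuum. This proves \ref{it:limit}.

\emph{Step 4: The semiclassical limit.} Let $f\in C_c^\infty$ have mean zero, and choose $\ell$ so large that its support lies inside a cube of side $\ell$. We apply \eqref{eq:oneloop} to all real multiples of $f$, and let $\theta\to0$ slowly. After undoing the rescaling, we find that $\hbar^{-1/2}\cO_\ep(f)$ converges in law on $(\R/2\ell\Z)^3$ to a centered Gaussian. Its variance is given by \eqref{eq:variance} with the periodic Green's function. By Proposition \ref{prop:doubling} and \eqref{eq:deltasmall}, passing to infinite volume changes the law by $O(\ell e^{-m_{\cl}\ell})+o(1)$ in total variation. We then let $\ell\to\infty$. The convergence is uniform in $\ep\le\hbar$, which proves the last assertion of the theorem.

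\emph{Step 5: Non-triviality.} Let $f(x)=f_1(x_1)f_2(x_2,x_3)\ne0$ be a test function, where $f_1\ge0$ is supported in $(0,\infty)$ and $f_2$ has mean zero. Let $\tilde f$ be its reflection in $\{x_1=0\}$. By taking the Fourier transform in $(x_2,x_3)$, one sees that the polarization $\Sigma(\tilde f,f)$ of \eqref{eq:variance} is strictly positive. By Step 4,
\[
\Cov\big(\sin(\hbar^{-1/2}\cO(\tilde f)),\ \sin(\hbar^{-1/2}\cO(f))\big)\to e^{-\Sigma(f)}\sinh\Sigma(\tilde f,f)>0 .
\]
For small $\hbar$, the Hilbert space thus contains a non-zero vector orthogonal to the vacuum. By \ref{it:limit}, we have $H\ne0$.

Finally, suppose that there are Gaussian limit points along a sequence $\hbar\to0$. Let $0\le h\le1$ be a non-zero test function, and let $f$ be the difference between $h$ and a non-trivial translate of $h$. By translation invariance and Step 4,
\[
\operatorname{Var}\cO(h)\ge\tfrac14\operatorname{Var}\cO(f)=\tfrac14\hbar\big(\Sigma(f)+o(1)\big).
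\]
Since $\cO(h)$ is a centered Gaussian, $\hbar\log\E\exp(-R\,\cO(h)/\hbar)\ge R^2(\Sigma(f)+o(1))/8$. By \eqref{eq:moments} and Fatou's lemma, the left-hand side is at most $CR\|h\|_{L^1}$. For large $R$, this is a contradiction. After decreasing $\hbar_0$, we obtain \ref{it:nontrivial}. \qed

\begin{thebibliography}{BCHZ26}

\bibitem[Bal82]{Bal82} T. Ba\l aban, \emph{(Higgs)$_{2,3}$ quantum fields in a finite volume I--III}, Comm. Math. Phys. 85 (1982), 86 (1982), 88 (1983).

\bibitem[Bal85]{Bal85} T. Ba\l aban, \emph{Ultraviolet stability of three-dimensional lattice pure gauge field theories}, Comm. Math. Phys. 102 (1985).

\bibitem[BBIJ84]{BBIJ84} T. Ba\l aban, D. Brydges, J. Imbrie, and A. Jaffe, \emph{The mass gap for Higgs models on a unit lattice}, Ann. Physics 158 (1984).

\bibitem[BIJ85]{BIJ85} T. Ba\l aban, J. Imbrie, and A. Jaffe, \emph{Renormalization of the Higgs model: minimizers, propagators and the stability of mean field theory}, Comm. Math. Phys. 97 (1985).

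\bibitem[BIJ88]{BIJ88} T. Ba\l aban, J. Imbrie, and A. Jaffe, \emph{Effective action and cluster properties of the abelian Higgs model}, Comm. Math. Phys. 114 (1988).

\bibitem[BG21]{BG21} N. Barashkov and M. Gubinelli, \emph{The $\Phi^4_3$ measure via Girsanov's theorem}, Electron. J. Probab. 26 (2021).

\bibitem[Bau13]{Bau13} R. Bauerschmidt, \emph{A simple method for finite range decomposition of quadratic forms and Gaussian fields}, Probab. Theory Related Fields 157 (2013).

\bibitem[BCG+80]{BCG80} G. Benfatto, M. Cassandro, G. Gallavotti, F. Nicol\`o, E. Olivieri, E. Presutti, and E. Scacciatelli, \emph{Ultraviolet stability in Euclidean scalar field theories}, Comm. Math. Phys. 71 (1980).

\bibitem[Bor75]{Bor75} C. Borell, \emph{The Brunn-Minkowski inequality in Gauss space}, Invent. Math. 30 (1975).

\bibitem[BC24]{BC24} B. Bringmann and S. Cao, \emph{Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions}, arXiv:2403.16878.

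\bibitem[BCHZ26]{BCHZ26} B. Bringmann, S. Cao, M. Hairer, and W. Zhao, \emph{Construction of the 2D non-Abelian Yang-Mills-Higgs measure via stochastic quantisation}, arXiv:2611.03640.

\bibitem[BFS81]{BFS81} D. Brydges, J. Fr\"ohlich, and E. Seiler, \emph{On the construction of quantized gauge fields III. The two-dimensional abelian Higgs model without cutoffs}, Comm. Math. Phys. 79 (1981).

\bibitem[CCHS24]{CCHS24} A. Chandra, I. Chevyrev, M. Hairer, and H. Shen, \emph{Stochastic quantisation of Yang-Mills-Higgs in 3D}, Invent. Math. 237 (2024).

\bibitem[Cha24]{Cha24} S. Chatterjee, \emph{A scaling limit of $SU(2)$ lattice Yang-Mills-Higgs theory}, arXiv:2401.10507.

\bibitem[CY25]{CY25} S. Chatterjee and O. Yakir, \emph{Correlation decay for $U(1)$ lattice Higgs theory: the case of small mass}, arXiv:2509.19176.

\bibitem[Duc21]{Duc21} P. Duch, \emph{Flow equation approach to singular stochastic PDEs}, arXiv:2109.11380.

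\bibitem[FILS78]{FILS78} J. Fr\"ohlich, R. Israel, E. H. Lieb, and B. Simon, \emph{Phase transitions and reflection positivity I}, Comm. Math. Phys. 62 (1978).

\bibitem[GJS75]{GJS75} J. Glimm, A. Jaffe, and T. Spencer, \emph{Phase transitions for $\phi^4_2$ quantum fields}, Comm. Math. Phys. 45 (1975).

\bibitem[Gro26]{Gro26} T. Grover, \emph{Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states}, arXiv:2611.07400.

\bibitem[GM24]{GM24} M. Gubinelli and S.-J. Meyer, \emph{The FBSDE approach to sine-Gordon up to $6\pi$}, arXiv:2401.13648.

\bibitem[KKS92]{KKS92} G. Keller, C. Kopper, and M. Salmhofer, \emph{Perturbative renormalization and effective Lagrangians in $\Phi^4_4$}, Helv. Phys. Acta 65 (1992).

\bibitem[Kin86]{Kin86} C. King, \emph{The $U(1)$ Higgs model I. The continuum limit; II. The infinite volume limit}, Comm. Math. Phys. 102 (1986), 103 (1986).

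\bibitem[OAI26]{OAI26} OpenAI, \emph{The periodic spin-one Haldane gap}, preprint (2026), github.com/openai/math.

\bibitem[OS78]{OS78} K. Osterwalder and E. Seiler, \emph{Gauge field theories on a lattice}, Ann. Physics 110 (1978).

\bibitem[Pol84]{Pol84} J. Polchinski, \emph{Renormalization and effective Lagrangians}, Nuclear Phys. B 231 (1984).

\bibitem[RYZ26]{RYZ26} F. Rajasekaran, O. Yakir, and Y. Zhou, \emph{Gaussian limits of lattice Higgs models with complete symmetry breaking}, arXiv:2603.24555.

\bibitem[Tay71]{Tay71} J. C. Taylor, \emph{Ward identities and charge renormalization of the Yang-Mills field}, Nuclear Phys. B 33 (1971).

\bibitem[Uhl82]{Uhl82} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\end{thebibliography}

\end{document}
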